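\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{booktabs,array}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Gt}{\widetilde G}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

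\begin{document}

\title[Sign changes of Hardy's function in short intervals]{Sign changes of Hardy's function\\ in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11M06, 11M26; Secondary 11L07, 11L15, 42B20}
\keywords{Riemann zeta-function, Hardy's function, gaps between critical zeros, Weyl differencing, cubic Weyl sums,
theta series, decoupling}

\begin{abstract}
We prove that, for all large $T$, the Riemann zeta-function has a zero $\frac12+i\gamma$ of odd order with
$T\le\gamma\le T+T^{15/98+\eps}$. The exponent $15/98=0.15306\ldots$ improves the exponents $5/32$ of Karatsuba and
$0.15594\ldots$ of Ivi\'c. It is also smaller than $2/13$, the value which their argument would give if the
Bombieri--Iwaniec method were pushed to its limit $3/20$. After a Weyl differencing we estimate the differenced sums
for all shifts together. The tool for this is a large sieve inequality for cubic Weyl sums, which we derive from
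decoupling for the moment curve in $\R^4$, applied to theta series.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Hardy's function and its zeros}
Let $\vartheta(t)=\arg\Ga(\frac14+\frac{it}2)-\frac t2\log\pi$. Hardy's function
\[
Z(t)=\e^{i\vartheta(t)}\zeta(\tfrac12+it)
\]
is real for real $t$, and its sign changes are the ordinates of the zeros of odd order of $\zeta(s)$ on the critical line.
Call a number $\theta$ \emph{admissible} if $Z$ changes sign in $[T,T+T^{\theta+\eps}]$ for every $\eps>0$ and all
$T\ge T_0(\eps)$. One expects that $0$ is admissible. Theorems on the proportion of zeros on the critical line say little
about this question, since they allow rare long stretches of the line without any zero.

Hardy and Littlewood \cite{HL} showed that $1/4$ is admissible. Some sixty years later Moser \cite{Mo} and
Balasubramanian \cite{Ba} obtained $1/6$, and Karatsuba \cite{Ka} obtained $5/32$. Ivi\'c \cite[Ch.~10]{Iv} put
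Karatsuba's argument into a general form: if $(k,l)$ is an exponent pair, then
\begin{equation}\label{eq:ivic}
\theta=\frac{k+l}{4k+4l+2}
\end{equation}
is admissible. With the classical pairs this gives $0.15594\ldots$. The method of Bombieri and Iwaniec \cite{BI}, for which
we refer to Huxley's book \cite{Hu}, gives slightly more. For instance, Bourgain's pair
$(\frac{13}{84}+\eps,\frac{55}{84}+\eps)$ from \cite{Bo} leads to $17/110$.

\subsection{Why the exponent $2/13$ is a barrier}\label{subsec:barrier}
Put $P=\sqrt{T/2\pi}$. To find a sign change in an interval of length $H$ one shows that a smoothed mean of $Z$ over the
interval is $o(1)$. Only the last $P/H$ terms of the Riemann--Siegel formula affect this mean. Van der Corput's
B-process turns them into a \emph{dual sum}
\begin{equation}\label{eq:dualintro}
S=\sum_{y\asymp V}\e(f(y)),\qquad |f'''|\asymp\frac1q,\qquad\text{where}\quad V=\frac P{H^2},\quad q=\frac P{H^3},
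\end{equation}
and the bound required is $S=o(Vq^{-1/2})$. This is trivial if $q$ is small, which explains the exponent $1/6$. If the bound
can be proved for $q\le V^{\sigma-\eps}$, then
\begin{equation}\label{eq:theta}
\theta=\frac{1-\sigma}{2(3-2\sigma)}
\end{equation}
is admissible.
\begin{center}\small
\begin{tabular}{@{}lll@{}}
\toprule
treatment of $S$ & $\sigma$ & $\theta$\\
\midrule
trivial \cite{Mo,Ba} & $0$ & $1/6=0.16666\ldots$\\
differencing and the pair $(\frac16,\frac23)$ \cite{Ka} & $1/6$ & $5/32=0.15625$\\
differencing and the best classical pairs \cite{Iv} & $0.1709\ldots$ & $0.15594\ldots$\\
differencing and the pair of \cite{Bo} & $4/21$ & $17/110=0.15454\ldots$\\
the pair $(\frac{89}{1282},\frac{997}{1282})$ of \cite{TTY}, applied to $S$ itself & $107/552$ & $445/2884=0.15429\ldots$\\
Proposition~\ref{prop:dual} below & $4/19$ & $15/98=0.15306\ldots$\\
\bottomrule
\end{tabular}
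\end{center}
The fourth and fifth lines result from inserting the quoted pairs into the classical argument. The set of known pairs is
still being enlarged (see \cite{Wa}), but we are not aware of a stated value of $\theta$ below the one in the fifth line.

A saving of $q^{1/2}$ in Weyl's inequality needs $q$ shifts, and each of the differenced sums must then be $O(V/q)$ on
average. For a shift of size $q$ the differenced sum has length $V$ and second derivative of size $1$. Sums of this shape
are the ones which decide the order of $\zeta(\frac12+it)$ at $t=V^2$. With ideal solutions of its two spacing problems,
the Bombieri--Iwaniec method bounds such a sum by $V^{4/5+\eps}$; this is its well-known limit $3/20$. That bound gives
$\sigma=1/5$ and $\theta=2/13=0.15384\ldots$, in agreement with \eqref{eq:ivic} for $(k,l)=(\frac3{20},\frac{13}{20})$. To pass
this value we shall use the fact that there are many differenced sums.

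\subsection{Results}
Our main result is that $15/98$ is admissible.

\begin{mainthm}[Gaps between critical zeros]\label{thm:main}
Let $\eps>0$. For $T\ge T_0(\eps)$ the function $Z$ changes sign in $[T,T+T^{15/98+\eps}]$. In particular, if
$\gamma_1<\gamma_2<\cdots$ are the positive ordinates of the zeros of $\zeta(s)$ on the critical line, then
\[
\gamma_{n+1}-\gamma_n\ll_\eps\gamma_n^{15/98+\eps}.
\]
\end{mainthm}

The proof depends on an estimate for families of cubic Weyl sums with small leading coefficient. For real $c,\mu$ and an
integer $N\ge2$ put
\[
S^*(c,\mu;N)=\max_{\beta\in\R}\ \max_{1\le N'\le N}\Bigl|\sum_{1\le n\le N'}\e\bigl(\beta n+\tfrac12cn^2+\tfrac13\mu n^3\bigr)\Bigr|.
\]

\begin{mainthm}[Large sieve for cubic sums]\label{thm:sieve}
Let $B,C,R\ge1$, $N\ge2$ and $\Delta\ge N^{-2/3}$. Let $(c_i,\mu_i)_{i\in\Ic}$ be a finite family of pairs of real numbers with
$C^{-1}\le\mu_iN^2\le C$. Suppose that
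\begin{enumerate}
\item[(a)] $\Ic$ is a union of at most $R$ sets, within each of which the $c_i$ lie in an interval of length $\Delta$ and
are at least $1/(CN)$ apart;
\item[(b)] for each $i$ there are at most $B$ indices $j$ with $\|c_i-c_j\|\le N^{-1}$ and $|\mu_i-\mu_j|\le N^{-3}$.
\end{enumerate}
Then
\[
\sum_{i\in\Ic}S^*(c_i,\mu_i;N)\ll_{C,\eps}B^{1/20}N^{13/20+\eps}(R\Delta N)^{19/20}.
\]
\end{mainthm}

We add three comments.

(i) Theorem~\ref{thm:main} is unconditional. It remains far from the expected exponent $0$; see Remark~\ref{rem:limits}.

(ii) Under (a) the family has $O(R\Delta N)$ members. So the average size of the sums decreases like the twentieth root of
their number. In the application $R$ is the number of shifts, and the factor $R^{-1/20}$ accounts for the difference
between $2/13$ and $15/98$.

(iii) Hypothesis (b) does not involve the linear coefficients or rational approximations to the $c_i$. It can be checked by
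elementary calculus.

\subsection{The method}\label{subsec:method}
The detection of sign changes, the B-process and the Weyl differencing are as in \cite{HL,Ka,Iv}. The division of a sum into
cubic Weyl sums, and the comparison of these under the modular group, are due to Bombieri and Iwaniec \cite{BI}. That a
family of sums can be estimated better than its members is a principle used by Huxley \cite{Hu} for sums with a parameter,
and decoupling was brought into the subject by Bourgain \cite{Bo}. We combine these ideas in the following way.

\emph{Cubic sums as theta series.} A cubic Weyl sum is a sum of theta series along an orbit of a unipotent flow on the space
$\Xc$ of affine lattices in the plane. The flow is the one preserving a parabola, which appears in the work of Elkies and
McMullen \cite{EM}; for theta series as functions on $\Xc$ see Marklof \cite{Ma}.

\emph{Decoupling on $\Xc$.} Moving the base point of the orbit slightly multiplies the term at time $s$ by $\e(p(s))$, to a
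good approximation, where $p$ is an arbitrary polynomial of degree four without constant term. The theorem of Bourgain,
Demeter and Guth \cite{BDG} therefore gives square root cancellation in $L^{20}(\Xc)$. The approximation is only valid for
a short range of scales, so we iterate, in the manner of Pramanik and Seeger \cite{PS}. Theta series are too large in the
cusp to belong to $L^{20}$, and we compensate by a weight, much as in the refined decoupling inequality of \cite{GIOW}.
Projection theorems, which are closely related to decoupling \cite{GGW}, have been applied to unipotent flows by
Lindenstrauss and Mohammadi \cite{LM}.

\emph{From the mean value to given sums.} Each of the given sums is essentially constant on a small box in $\Xc$, and
hypothesis (b) bounds the overlap of these boxes.

\subsection{Organisation and conventions}
Section~\ref{sec:outline} is an outline. Section~\ref{sec:theta} introduces theta series on $\Xc$, Section~\ref{sec:moment}
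contains the twentieth moment estimate, and Theorem~\ref{thm:sieve} is proved in Section~\ref{sec:sieve}.
Section~\ref{sec:transf} reduces Theorem~\ref{thm:main} to the dual sum, which is estimated in Section~\ref{sec:dual}.
Section~\ref{sec:proof} finishes the proof, and Section~\ref{sec:remarks} consists of remarks.

We write $\e(x)=\e^{2\pi ix}$, $\widehat\omega(\xi)=\int\omega(x)\e(-x\cdot\xi)\,dx$, and $\|x\|$ for the distance from $x$ to
the nearest integer. The small positive number $\eps$ may change from line to line, whereas $\delta\in(0,\frac1{100}]$ stays
fixed. Implied constants may depend on both.

\section{Outline of the proof}\label{sec:outline}

In this section we suppress factors $T^\eps$.

\subsection{Step 1: reduction to the dual sum}
The mean of $|Z|$ over an interval of length $H$ is $\gg1$. So $Z$ changes sign if the mean of $Z$ itself is small
(Proposition~\ref{prop:detect}). That mean is $P^{-1/2}$ times a sum of $\e(P^2\log n)$ over $0\le P-n\ll P/H$. The second
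derivative of the phase is close to $-1$ in this range. Adding the integer $\frac12(n^2+n)$ makes it $O(1/H)$, and the
B-process then produces the short sum \eqref{eq:dualintro}, with
\[
f'(y)=\sqrt{Py+y^2/4}-P-y/2
\]
(Lemma~\ref{lem:transf}).

\subsection{Step 2: differencing}
By Weyl's inequality with $q$ shifts it is enough to show that
\begin{equation}\label{eq:goal}
\sum_{1\le h\le q}|S_h|\ll V,\qquad S_h=\sum_{y\asymp V}\e\bigl(f(y+h)-f(y)\bigr).
\end{equation}
For $h\asymp q$ we cut $S_h$ into blocks of length $N=V^{1/2}$. On a block the phase is a cubic polynomial up to a bounded
error. Its quadratic and cubic coefficients determine both $h$ and the position of the block. Hence the $qV^{1/2}$ blocks
form a family as in Theorem~\ref{thm:sieve}, with $B\ll1$.

\subsection{Step 3: the family of cubic sums}
Each block is $N^{1/3}$ times a sum $F(z)$ of $\ell=N^{1/3}$ theta series, where $z\in\Xc$ depends on the block but the
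function $F$ does not. Apart from the weight needed in the cusp,
\[
\int_\Xc|F|^{20}\ll\ell^{10}
\]
(Proposition~\ref{prop:moment}). The boxes on which $|F|$ is essentially constant have volume $\ell^{-9}$, and boxes belonging
to different blocks are essentially disjoint (Lemma~\ref{lem:boxes}). So the twentieth powers of the blocks add up to at most
$N^{20/3}\ell^{19}=N^{13}$.

\subsection{Bookkeeping of exponents}
By H\"older's inequality the left side of \eqref{eq:goal} is
\[
\ll N^{13/20}(qV^{1/2})^{19/20}=q^{19/20}V^{4/5}.
\]
This is at most $V$ if $q^{19}\le V^4$, that is, if $P^{15}\le H^{49}$. Since $P\asymp T^{1/2}$, we arrive at $H=T^{15/98}$.

\section{Theta series on the space of affine lattices}\label{sec:theta}

\subsection{Quadratic Hamiltonians}
Let $G=SL_2(\R)\ltimes\R^2$ be the group of affine maps of determinant one of the $(x,\xi)$-plane. We denote the linear part of
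$g\in G$ by $g_0$, and put
\[
n_-(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad d(\rho)=\begin{pmatrix}\rho&0\\0&1/\rho\end{pmatrix},\qquad
n_+(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}.
\]
On the Schwartz space $\Sc=\Sc(\R)$ let $X$ be multiplication by $x$, and let $D=\frac1{2\pi i}\frac d{dx}$. For a real
polynomial $p(x,\xi)$ of degree at most two, let $\Op(p)$ be obtained by substituting $X$ for $x$ and $D$ for $\xi$, with
$\Op(x\xi)=\frac12(XD+DX)$.

\begin{fact}[Schr\"odinger--Weil representation; {\cite[Chs.~1 and 4]{Fo}}]\label{fact:weil}
The unitary operators $\e(\Op(p))$ generate a Lie group $\Gt$, which acts smoothly on $\Sc$. In particular, the images of a
bounded subset of $\Sc$ under a compact subset of $\Gt$ form a bounded set. There is a continuous homomorphism
$U\mapsto\overline U$ of $\Gt$ onto $G$, whose kernel consists of the scalars of modulus one, such that
\begin{equation}\label{eq:egorov}
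U^{-1}\Op(p)\,U=\Op(p\circ\overline U).
\end{equation}
The image of $\e(t\Op(p))$ is the time $t$ map of the flow $\dot x=-\partial_\xi p$, $\dot\xi=\partial_xp$.
\end{fact}

The group $\Gt$ contains the Fourier transform, which maps to a rotation through a right angle. It also contains the
following operators, shown with their images; here $p$ is a real polynomial in $x$ of degree at most two.
\[
\psi(x-s):\ (x+s,\xi),\qquad\e(p(x))\psi(x):\ (x,\xi+p'(x)),\qquad\rho^{-1/2}\psi(x/\rho):\ d(\rho).
\]
We shall use the one-parameter group $U_s=\e(s(X^2-D))$. Explicitly,
\begin{equation}\label{eq:Us}
U_s\bigl[\e(\tfrac13x^3)b(x)\bigr]=\e(\tfrac13x^3)b(x-s),\qquad u_s(x,\xi):=\overline{U_s}(x,\xi)=(x+s,\ \xi+2sx+s^2).
\end{equation}
Put
\[
p_1=x,\qquad p_2=x^2,\qquad p_3=x\xi,\qquad p_4=\xi^2,\qquad\gamma(v)=(v,v^2,v^3,v^4).
\]

\begin{lemma}\label{lem:conj}
Let $\ell\ge1$, $s\ll\ell$ and $\tau\in\R^4$, and put $E_\tau=\e\bigl(\sum_{j=1}^4\tau_j\ell^{-j}\Op(p_j)\bigr)$. Then
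\[
E_\tau U_s=\e\bigl(\tau\cdot\gamma(s/\ell)\bigr)\,U_s\,\e(\Op(r_{\tau,s})),
\]
where $r_{\tau,s}$ is a polynomial of degree at most two whose coefficients are linear in $\tau$ and $O(|\tau|/\ell)$.
\end{lemma}
\begin{proof}
By \eqref{eq:Us}, the polynomial $p_j\circ u_s$ has constant term $s^j$, and its other coefficients are $O(\ell^{j-1})$. Now use
\eqref{eq:egorov} with $U=U_s$.
\end{proof}

\subsection{The theta functional}
Let $\Ga\subset G$ be the stabiliser of the set $(\frac12,\frac12)+\Z^2$. It is conjugate to $SL_2(\Z)\ltimes\Z^2$; its linear
parts form $SL_2(\Z)$, and its translations form $\Z^2$. The group $G$ acts from the right on
\[
\Xc=\Ga\backslash G
\]
and preserves a probability measure $dz$. For $\psi\in\Sc$ and $z=\Ga g$, $g=\overline U$, define
\[
\Theta(\psi)=\sum_{n\in\Z}\psi(n),\qquad[z,\psi]=|\Theta(U\psi)|,\qquad\alpha(z)=\max_{v\in\Z^2\setminus\{0\}}|g_0^{-1}v|^{-1}.
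\]

\begin{lemma}\label{lem:theta}
\begin{enumerate}
\item[(a)] The quantity $[z,\psi]$ is well defined, and $[z\overline U,\psi]=[z,U\psi]$ for $U\in\Gt$.
\item[(b)] We have $\int_\Xc\alpha(z)\,dz<\infty$, and $\alpha(zg)\asymp\alpha(z)$ uniformly for $g$ in a compact set.
\item[(c)] We have $[z,\psi]\ll\alpha(z)^{1/2}$ uniformly for $\psi$ in a bounded subset of $\Sc$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The functional $\Theta$ is unchanged by the translation by $1$, by multiplication with $\e(x)$ or $\e(\frac12(x^2+x))$, and,
by Poisson summation, by the Fourier transform. The images of these four operators lie in $\Ga$. The group they generate
contains $\Z^2$ and has linear part $SL_2(\Z)$, so it equals $\Ga$. The identity is immediate from the definition.

(b) and (c). The second claim of (b) is clear. By reduction theory for $SL_2(\Z)$, every $z$ has a representative
$g=t\,d(\rho)k$, where $t$ is a translation, $\rho\ge1$, and $k$ lies in a fixed compact subset of $SL_2(\R)$. Then
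$\alpha(z)\asymp\rho$. Thus $\alpha$ is comparable to $y^{1/2}$ in the usual fundamental domain in the upper half-plane, and
$y^{1/2}$ is integrable there against $y^{-2}dx\,dy$. Moreover, for some $s\in\R$ and some $\psi_1$ in a bounded subset of $\Sc$,
\[
[z,\psi]\le\rho^{-1/2}\sum_{n\in\Z}\Bigl|\psi_1\Bigl(\frac{n-s}\rho\Bigr)\Bigr|\ll\rho^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:height}
Let $\rho\ge2$ and $A_\rho(c)=\alpha(\Ga n_-(c)d(\rho))$. For every interval $J$,
\[
\int_JA_\rho(c)\,dc\ll\bigl(|J|+\rho^{-1}\bigr)\log^2\rho .
\]
\end{lemma}
\begin{proof}
The inverse of $n_-(c)d(\rho)$ sends $(r,b)$ to $(r/\rho,\ \rho(b-cr))$. If this vector has length less than $1$ and
$(r,b)\ne0$, then $1\le|r|\le\rho$ and $|b-cr|\le1/\rho$. Hence
\[
A_\rho(c)\le1+\sum_{1\le r\le\rho}\ \sum_{b:\,|b-cr|\le1/\rho}\min\Bigl(\frac\rho r,\frac1{\rho|b-cr|}\Bigr).
\]
For given $r$ there are $O(r|J|+1)$ integers $b$ which occur for some $c\in J$. Each contributes $O((r\rho)^{-1}\log\rho)$ to
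the integral. Summation over $r$ gives the result.
\end{proof}

\section{A twentieth moment estimate}\label{sec:moment}

We now prove square root cancellation for sums of theta series along the orbits of $u_s$. We use the following form of the
decoupling theorem for the moment curve.

\begin{fact}[Bourgain--Demeter--Guth; \cite{BDG}, see also \cite{GLYZ}]\label{fact:BDG}
Let $K\ge1$ be an integer. For $1\le k\le K$ let $f_k\in\Sc(\R^4)$, and suppose that $\widehat{f_k}$ is supported within distance
$K^{-4}$ of the arc $\gamma([\frac{k-1}K,\frac kK])$. Then
\[
\Bigl\|\sum_kf_k\Bigr\|_{20}\ll_\eps K^\eps\Bigl(\sum_k\|f_k\|_{20}^2\Bigr)^{1/2}.
\]
\end{fact}

\begin{proposition}\label{prop:moment}
Let $\Bc$ be a bounded subset of $\Sc$ and $L\ge1$. Let $\psi_s\in\Bc$ for the integers $s$ with $|s|\le L$. Then
\[
\int_\Xc\Bigl[z,\sum_{|s|\le L}U_s\psi_s\Bigr]^{20}\Bigl(\sum_{|s|\le2L}\alpha(zu_s)\Bigr)^{-9}dz\ll_{\Bc,\eps}L^{1+\eps}.
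\]
\end{proposition}
\begin{proof}
We may assume that $0\in\Bc$. For a set $I$ of consecutive integers and functions $\psi_s\in\Bc$ put
\[
\Psi_I=\sum_{s\in I}U_s\psi_s,\qquad W_I(z)=\sum_{s\in I}\alpha(zu_s).
\]
Let $\Dc(\ell)$ be the supremum of $\int_\Xc[z,\Psi_I]^{20}W_I(z)^{-9}dz$ over all such data with $\#I=\ell$. Since $dz$ is invariant
under $u_s$, it is enough to consider $I=\{0,\dots,\ell-1\}$. By Lemma~\ref{lem:theta} and Cauchy's inequality,
\begin{equation}\label{eq:trivial}
[z,\Psi_I]\ll\sum_{s\in I}\alpha(zu_s)^{1/2}\le(\ell W_I(z))^{1/2},\qquad\int_\Xc W_I(z)\,dz\ll\ell .
\end{equation}
In particular $\Dc(\ell)\ll\ell^{11}$. Fix an integer $J\ge6$. We claim that for integers $K\ge2$,
\begin{equation}\label{eq:recursion}
\Dc(\ell)\ll K^{1+\eps}\,\Dc(\ell/K)+1\qquad(\ell=K^j,\ 6\le j\le J).
\end{equation}
Here and below the implied constants may depend on $J$ and $\Bc$.

\emph{Step 1: perturbing the base point.} Divide $I$ into $K$ consecutive blocks $I_1,\dots,I_K$ of length $\ell/K$. Fix
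$z=\Ga\overline U$, let $E_\tau$ be as in Lemma~\ref{lem:conj}, and put
\[
\phi_k(\tau)=\Theta(UE_\tau\Psi_{I_k})=\sum_{s\in I_k}\e\bigl(\tau\cdot\gamma(s/\ell)\bigr)\,\Theta\bigl(UU_s\,\e(\Op(r_{\tau,s}))\psi_s\bigr).
\]
Then $|\phi_k(\tau)|=[z\overline{E_\tau},\Psi_{I_k}]$ and $|\sum_k\phi_k(\tau)|=[z\overline{E_\tau},\Psi_I]$.

Suppose that $|\tau|\le K^5$. Since $\ell\ge K^6$, the coefficients of $r_{\tau,s}$ are $O(1/K)$. So the operators
$\e(t\Op(r_{\tau,s}))$, $0\le t\le1$, lie in a fixed compact subset of $\Gt$. Lemmas~\ref{lem:conj} and~\ref{lem:theta}(b) give
$\alpha(z\overline{E_\tau}u_s)\asymp\alpha(zu_s)$ for $s\in I$, whence
\begin{equation}\label{eq:stable}
W_{I_k}(z\overline{E_\tau})\asymp W_{I_k}(z),\qquad W_I(z\overline{E_\tau})\asymp W_I(z)\qquad(|\tau|\le K^5).
\end{equation}
Let $A=2J+2$. For the same $\tau$, Taylor's formula with integral remainder gives
\[
\e(\Op(r_{\tau,s}))\psi_s=\sum_{0\le a<A}\frac{(2\pi i\Op(r_{\tau,s}))^a}{a!}\,\psi_s+K^{-A}\psi_{\tau,s},
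\]
where $\psi_{\tau,s}$ lies in a bounded subset of $\Sc$ depending only on $\Bc$ and $A$. For all $\tau\in\R^4$ let
$\phi_k^\circ(\tau)$ be defined like $\phi_k(\tau)$, but with the Taylor polynomial in place of $\e(\Op(r_{\tau,s}))\psi_s$. Thus
$\phi_k^\circ$ is a combination of the functions $\e(\tau\cdot\gamma(s/\ell))$, $s\in I_k$, whose coefficients are polynomials
in $\tau$. As in \eqref{eq:trivial},
\begin{equation}\label{eq:approx}
\begin{aligned}
\phi_k(\tau)-\phi_k^\circ(\tau)&\ll K^{-A}(\ell W_I(z))^{1/2}&&(|\tau|\le K^5),\\
\phi_k^\circ(\tau)&\ll(1+|\tau|)^A(\ell W_I(z))^{1/2}&&(\tau\in\R^4).
\end{aligned}
\end{equation}

\emph{Step 2: decoupling.} Fix $\eta\in\Sc(\R^4)$ with $\eta(0)=1$ and $\widehat\eta$ supported in the unit ball. The functions
$f_k(\tau)=\phi_k^\circ(\tau)\eta(\tau/K^4)$ satisfy the hypothesis of Fact~\ref{fact:BDG}. Let $\nu$ be the restriction of the
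measure $K^{-16}|\eta(\tau/K^4)|^{20}d\tau$ to the ball $|\tau|\le K^5$. Its total mass is $\asymp1$. By the rapid decay of $\eta$,
\[
K^{-16}\int_{|\tau|>K^5}(1+|\tau|)^{20A}|\eta(\tau/K^4)|^{20}d\tau\ll K^{-20A}.
\]
We apply Fact~\ref{fact:BDG}, discard the range $|\tau|>K^5$, and replace $\phi_k^\circ$ by $\phi_k$ on both sides. By
\eqref{eq:approx} the error is $\ll K^{2-A}(\ell W_I(z))^{1/2}\le\ell^{-1}W_I(z)^{1/2}$. Therefore
\begin{equation}\label{eq:decoupled}
\Bigl\|\sum_k\phi_k\Bigr\|_{L^{20}(\nu)}\ll K^\eps\Bigl(\sum_k\|\phi_k\|_{L^{20}(\nu)}^2\Bigr)^{1/2}+\ell^{-1}W_I(z)^{1/2}.
\end{equation}

\emph{Step 3: integration over $\Xc$.} Since $W_I=\sum_kW_{I_k}$, H\"older's inequality gives
\[
\Bigl(\sum_kb_k^2\Bigr)^{10}\le W_I(z)^9\sum_k\frac{b_k^{20}}{W_{I_k}(z)^9}\qquad(b_k\ge0).
\]
Raise \eqref{eq:decoupled} to the twentieth power, divide by $W_I(z)^9$, and use \eqref{eq:stable}. This yields
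\[
\int\frac{[z\overline{E_\tau},\Psi_I]^{20}}{W_I(z\overline{E_\tau})^9}\,d\nu(\tau)\ll
K^\eps\sum_{k=1}^K\int\frac{[z\overline{E_\tau},\Psi_{I_k}]^{20}}{W_{I_k}(z\overline{E_\tau})^9}\,d\nu(\tau)+\ell^{-20}W_I(z).
\]
Now integrate over $z$. The measure $dz$ is invariant under each $\overline{E_\tau}$, so \eqref{eq:recursion} follows.

\emph{Step 4: iteration.} From \eqref{eq:recursion} and $\Dc(K^5)\ll K^{55}$ we get $\Dc(K^J)\ll K^{J(1+\eps)+50}$. Take
$J\ge50/\eps$, and let $K$ be the least integer with $K^J\ge2L+1$. If $L$ is large, then $K^J\le3L$, so there is a set of $K^J$
consecutive integers in $[-2L,2L]$ which contains all integers of $[-L,L]$. We put $\psi_s=0$ for $|s|>L$ and obtain the
proposition. For bounded $L$ it follows from \eqref{eq:trivial}.
\end{proof}

\section{The large sieve for cubic sums}\label{sec:sieve}

In this section we prove Theorem~\ref{thm:sieve}. All constants may depend on $C$. We may assume that $N$ is large, because
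(a) implies
\begin{equation}\label{eq:Q}
\#\Ic\ll Q:=R\Delta N .
\end{equation}
Put
\[
\ell=N^{1/3},\qquad\rho_i=\mu_i^{-1/3}\asymp\ell^2 .
\]

\subsection{Cubic sums as values of one function on $\Xc$}
Fix $a\in C_c^\infty(\R)$ with $a=1$ on $[0,C]$ and $\supp a\subset[-2C,2C]$, and let
\begin{equation}\label{eq:Psi}
\Psi(x)=\e(\tfrac13x^3)\,a(x/\ell).
\end{equation}
Then $a(n/\rho_i\ell)=1$ for $1\le n\le N$. The indicator function of $\{1,\dots,N'\}$ has the form
$\int_0^1k(\beta)\e(\beta n)\,d\beta$ with $\int_0^1|k|\ll\log N$. Hence there is a real $\beta_i$ with
\begin{equation}\label{eq:complete}
S^*(c_i,\mu_i;N)\ll\Bigl|\sum_{n\in\Z}\e\bigl(\beta_in+\tfrac12c_in^2\bigr)\Psi(n/\rho_i)\Bigr|\log N\ll\ell\,[z_i,\Psi]\log N .
\end{equation}
Here $z_i=\Ga g_i$, and $g_i$ is the image in $G$ of the operator $\psi\mapsto\e(\beta_ix+\frac12c_ix^2)\rho_i^{-1/2}\psi(x/\rho_i)$.
The linear part of $g_i$ is $n_-(c_i)d(\rho_i)$.

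\subsection{Boxes}
Let $L_0=\ell(X^2-D)$ and $L_j=\ell^{-j}\Op(p_j)$ for $1\le j\le4$. For $\tau=(\tau_0,\dots,\tau_4)$ let $b(\tau)\in G$ be the image of
\[
\e(\tau_0L_0)\,\e(\tau_1L_1)\,\e(\tau_2L_2)\,\e(\tau_3L_3)\,\e(\tau_4L_4).
\]
By Fact~\ref{fact:weil} and \eqref{eq:Us}, the linear part of $b(\tau)$ and the image of the origin are
\begin{equation}\label{eq:box}
n_-\bigl(2\tau_0\ell+2\tau_2\ell^{-2}\bigr)\,d\bigl(\exp(-\tau_3\ell^{-3})\bigr)\,n_+\bigl(-2\tau_4\ell^{-4}\bigr)
\qquad\text{and}\qquad\bigl(\tau_0\ell,\ \tau_1\ell^{-1}+\tau_0^2\ell^2\bigr).
\end{equation}
Haar measure on $G$ is the product of Haar measure on the linear part and Lebesgue measure on the image of the origin. On
matrices $n_-(c)d(\rho)n_+(t)$ with $\rho\asymp1$ the first factor is $\asymp dc\,d\rho\,dt$. So for bounded $\tau$, Haar measure in
the coordinates $\tau$ is
\begin{equation}\label{eq:haar}
\asymp\ell\cdot\ell^{-1}\cdot\ell^{-2}\cdot\ell^{-3}\cdot\ell^{-4}\,d\tau=\ell^{-9}d\tau .
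\end{equation}
For a constant $\kappa\in(0,1)$ put $\Omega_i=\{z_ib(\tau):\tau\in[0,\kappa]^5\}\subset\Xc$.

\begin{lemma}\label{lem:boxes}
If $\kappa$ is small enough in terms of $C$, then each map $\tau\mapsto z_ib(\tau)$ is injective on $[0,\kappa]^5$, and no point
of $\Xc$ lies in more than $B$ of the sets $\Omega_i$.
\end{lemma}
\begin{proof}
Suppose that $\gamma g_ib(\tau)=g_jb(\tau')$ with $\gamma\in\Ga$. Since $d(\rho)n_-(c)=n_-(c/\rho^2)d(\rho)$, the linear part of
$g_ib(\tau)$ is $n_-(c)d(\rho)n_+(t)$ with
\[
c=c_i+O(\kappa/N),\qquad\rho=\rho_i\bigl(1+O(\kappa/N)\bigr),\qquad t\ll\kappa\ell^{-4}.
\]
Let $c',\rho',t'$ belong to $g_jb(\tau')$ in the same way. Then
\[
\gamma_0=n_-(c')\begin{pmatrix}\rho'/\rho&\rho\rho'(t'-t)\\0&\rho/\rho'\end{pmatrix}n_-(-c).
\]
The upper right entry of $\gamma_0$ is $\rho\rho'(t'-t)\ll\kappa$. Being an integer, it vanishes. Then $\rho'/\rho$ and
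$\rho/\rho'$ are both positive integers, so $\rho=\rho'$ and $\gamma_0=n_-(c'-c)$. It follows that
\[
\|c_i-c_j\|\ll\kappa N^{-1},\qquad|\mu_i-\mu_j|\ll\kappa N^{-3}.
\]
For small $\kappa$, hypothesis (b) now gives the second assertion.

If $i=j$, then $c'-c$ is an integer of size $O(\kappa/N)$, so $\gamma$ is a translation by a vector of $\Z^2$. By
\eqref{eq:box}, we have $\tau_3=\tau_3'$, $\tau_4=\tau_4'$ and $(\tau_0'-\tau_0)\ell=(\tau_2-\tau_2')\ell^{-2}$. The first coordinate
of the translation is $\rho_i(\tau_0'-\tau_0)\ell\ll\kappa$, so it is zero. Hence $\tau_0=\tau_0'$ and $\tau_2=\tau_2'$. The second
coordinate is then $(\tau_1'-\tau_1)/(\rho_i\ell)$, which must be zero as well.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sieve}}
\emph{Step 1: from a point to its box.} Fix $\kappa$ as in Lemma~\ref{lem:boxes}. For $\phi\in C^1[0,\kappa]$ we have
$|\phi(0)|^{20}\ll\int_0^\kappa(|\phi|^{20}+|\phi'|^{20})$. The derivative of $\Theta(U\e(tL_j)\psi)$ with respect to $t$ is
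$2\pi i\,\Theta(U\e(tL_j)L_j\psi)$. We use this for $j=0,1,\dots,4$ in turn, and obtain
\begin{equation}\label{eq:sobolev}
[z_i,\Psi]^{20}\ll\sum_{\Psi'}\int_{[0,\kappa]^5}[z_ib(\tau),\Psi']^{20}\,d\tau\ll\ell^9\sum_{\Psi'}\int_{\Omega_i}[z,\Psi']^{20}\,dz,
\end{equation}
where $\Psi'$ runs over the $32$ functions $L_4^{m_4}\cdots L_0^{m_0}\Psi$ with $m_j\in\{0,1\}$. The second inequality comes from
\eqref{eq:haar} and the injectivity in Lemma~\ref{lem:boxes}.

\emph{Step 2: the mean value.} On a function of the shape \eqref{eq:Psi}, the operators $\ell^{-1}X$, $\ell^{-2}D$ and $L_0$ act
by replacing $a(v)$ with $va(v)$, $v^2a(v)+\ell^{-3}Da(v)$ and $-Da(v)$, respectively. Each of $L_1,\dots,L_4$ is a fixed
polynomial in $\ell^{-1}X$ and $\ell^{-2}D$. Hence $\Psi'(x)=\e(\frac13x^3)a_1(x/\ell)$, where $a_1$ is supported in $[-2C,2C]$ and
each derivative of $a_1$ is bounded independently of $\ell$. Choose $\chi\in C_c^\infty([-1,1])$ with $\sum_{s\in\Z}\chi(x-s)=1$. By
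\eqref{eq:Us},
\[
\Psi'=\sum_{|s|\le3C\ell}U_s\psi_s,\qquad\psi_s(x)=\e(\tfrac13x^3)\,\chi(x)\,a_1\Bigl(\frac{x+s}\ell\Bigr),
\]
and the $\psi_s$ lie in a fixed bounded subset of $\Sc$. Proposition~\ref{prop:moment} gives
\begin{equation}\label{eq:mean}
\int_\Xc[z,\Psi']^{20}W(z)^{-9}dz\ll\ell^{1+\eps},\qquad W(z)=\sum_{|s|\le6C\ell}\alpha(zu_s).
\end{equation}

\emph{Step 3: the weights.} Let $W_i=\sup_{\Omega_i}W$. We apply Lemma~\ref{lem:conj} to each of the four factors $\e(\tau_jL_j)$,
$j\ge1$. For $|s|\le6C\ell$ this shows that $b(\tau)u_s=u_{s+\tau_0\ell}\,k$ with $k$ in a fixed compact set. The linear part of
$g_iu_s$ is $n_-(c_i+2s\rho_i^{-2})d(\rho_i)$, and $\rho_i\asymp\ell^2$. So Lemma~\ref{lem:theta}(b) gives, with a constant $C'$,
\[
W_i\ll\int_{|s|\le8C\ell}\alpha(z_iu_s)\,ds\ll\ell^4\int_{|c-c_i|\le C'/N}A_{\ell^2}(c)\,dc .
\]
Within each of the sets in hypothesis (a), the ranges of integration have bounded overlap and lie in an interval of length
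$O(\Delta)$. Since $\Delta\ge\ell^{-2}$, Lemma~\ref{lem:height} shows that
\begin{equation}\label{eq:weights}
\sum_iW_i\ll\ell^4R\Delta\log^2N=\ell Q\log^2N .
\end{equation}

\emph{Step 4: conclusion.} By \eqref{eq:sobolev}, \eqref{eq:mean} and Lemma~\ref{lem:boxes},
\[
\sum_i[z_i,\Psi]^{20}W_i^{-9}\ll B\ell^{10+\eps}.
\]
H\"older's inequality, together with \eqref{eq:Q} and \eqref{eq:weights}, now gives
\[
\sum_i[z_i,\Psi]\le\Bigl(\sum_i\frac{[z_i,\Psi]^{20}}{W_i^9}\Bigr)^{1/20}\Bigl(\sum_iW_i\Bigr)^{9/20}(\#\Ic)^{1/2}
\ll B^{1/20}\ell^{19/20+\eps}Q^{19/20}.
\]
We insert this into \eqref{eq:complete}. Since $\ell^{39/20}=N^{13/20}$, the theorem follows.\qed

\section{Sign changes and the dual sum}\label{sec:transf}

From now on $T$ is large, and
\begin{equation}\label{eq:param}
P=\sqrt{T/2\pi},\qquad H_0=P^{15/49+\delta},\qquad H=H_0P^\delta .
\end{equation}
The arguments of this section are classical (cf.\ \cite{Ka} and \cite[Ch.~10]{Iv}). We include them because we need the exact
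form of the dual phase.

\subsection{Detection of a sign change}
Fix an even function $\omega\in\Sc$ with $\omega\ge0$, $\widehat\omega(0)=1$ and $\supp\widehat\omega\subset[-1,1]$. Put
\[
\Pc=\sum_{n\le P}n^{-1/2+iT}\,\widehat\omega\Bigl(\frac{H_0}{2\pi}\log\frac Pn\Bigr).
\]

\begin{proposition}\label{prop:detect}
If $|\Pc|\le\frac14$, then $Z$ changes sign in $[T-H,T+H]$.
\end{proposition}
\begin{proof}
For a function $\phi$ let $\mathcal M(\phi)=H_0^{-1}\int_{-H}^H\phi(u)\omega(u/H_0)\,du$. Since $H/H_0=P^\delta$, we have, uniformly in real
$\lambda$,
\begin{equation}\label{eq:window}
\mathcal M(\e^{i\lambda u})=\widehat\omega(\lambda H_0/2\pi)+O(T^{-2}).
\end{equation}
Let $t=T+u$ with $|u|\le H$. By \cite[Thm.~4.11]{Ti}, $\zeta(\frac12+it)=\sum_{n\le T}n^{-1/2-it}+O(T^{-1/2})$. In \eqref{eq:window}
with $\lambda=-\log n$ the main term vanishes unless $n=1$. Hence
\[
\mathcal M(|Z(T+u)|)\ge\bigl|\mathcal M\bigl(\zeta(\tfrac12+iT+iu)\bigr)\bigr|=1+O(T^{-1/2}).
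\]
The Riemann--Siegel formula \cite[\S4.17]{Ti} states that
\[
Z(t)=2\sum_{n\le\sqrt{t/2\pi}}n^{-1/2}\cos(\vartheta(t)-t\log n)+O(t^{-1/4}).
\]
Replacing the limit of summation by $P$ affects at most one term. By Stirling's formula,
$\vartheta(T+u)=\vartheta(T)+u\log P+O(H^2/T)$. As $H\le T^{1/4}$, it follows from \eqref{eq:window} that
\[
\mathcal M(Z(T+u))=2\Re\bigl(\e^{-i\vartheta(T)}\Pc\bigr)+O(T^{-1/4}).
\]
If $|\Pc|\le\frac14$, then $|\mathcal M(Z(T+u))|<\mathcal M(|Z(T+u)|)$. So $Z$ takes both signs.
\end{proof}

\subsection{The transformation}

\begin{fact}[B-process; {\cite[Lemma~3.6]{GK}}]\label{fact:B}
Let $F$ be a real $C^4$ function on an interval $I$ of length at most $M$, where $M\ge1$. Assume that $-F''\asymp\lambda$,
$F'''\ll\lambda/M$ and $F^{(4)}\ll\lambda/M^2$ on $I$. For $\nu\in F'(I)$ define $x_\nu$ by $F'(x_\nu)=\nu$. Then
\[
\sum_{n\in I\cap\Z}\e(F(n))=\sum_{\nu\in F'(I)\cap\Z}\frac{\e(F(x_\nu)-\nu x_\nu-\frac18)}{|F''(x_\nu)|^{1/2}}
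+O\bigl(\lambda^{-1/2}+\log(2+\lambda M)\bigr).
\]
\end{fact}

Let $f$ be a function on $(0,\infty)$ with
\begin{equation}\label{eq:f}
f'(y)=g(y)-P-\frac y2,\qquad g(y)=\sqrt{Py+y^2/4}.
\end{equation}
For $V\ge1$ let $S(V)$ be the supremum of $\bigl|\sum_{y\in\mathcal J}\e(f(y))\bigr|$ over all sets $\mathcal J\subset[V,5V]$ of the form
$\{y_0+1,y_0+2,\dots,y_0+m\}$ with $y_0$ real.

\begin{lemma}\label{lem:transf}
We have
\[
\Pc\ll\Bigl(P^{-1/6}+\sup_{1\le V\ll P/H_0^2}(PV)^{-1/4}S(V)\Bigr)\log P .
\]
\end{lemma}
\begin{proof}
Only integers with $0\le P-n\ll P/H_0$ occur in $\Pc$, and those with $P-n\le P^{1/3}$ contribute $O(P^{-1/6})$. In this range
the coefficient of $n^{iT}$ has size and total variation $O(P^{-1/2})$. Moreover
\[
n^{iT}=\e(F(n)),\qquad F(x)=P^2\log x+\tfrac12(x^2+x).
\]
By dyadic subdivision and partial summation,
\[
\Pc\ll P^{-1/6}+P^{-1/2}\log P\,\sup\Bigl|\sum_{M<P-n\le M'}\e(F(n))\Bigr|,
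\]
the supremum being over $P^{1/3}\le M\ll P/H_0$ and $M<M'\le2M$. For $M\le P-x\le2M$ we have
\[
-F''(x)=\frac{P^2}{x^2}-1\asymp\frac MP,\qquad F'''(x)\ll\frac1P,\qquad F^{(4)}(x)\ll\frac1{P^2}.
\]
So Fact~\ref{fact:B} applies with $\lambda=M/P$, and its error term is $O(P^{1/3})$. Put $V=M^2/P$ and $y=\nu-2P-\frac12$. The
equation $F'(x_\nu)=\nu$ reads $y=(P-x_\nu)^2/x_\nu$. Therefore
\[
V\le y\le5V,\qquad x_\nu=P+\frac y2-g(y).
\]
The derivative of $F(x_\nu)-\nu x_\nu$ with respect to $\nu$ is $-x_\nu=f'(y)$. So the dual phase is $f(y)$, up to an additive
constant. The factor $|F''(x_\nu)|^{-1/2}$ is monotonic in $\nu$ and of size $(P/M)^{1/2}=(P/V)^{1/4}$. If $V\ge1$, partial summation
bounds the sum over $\nu$ by $O((P/V)^{1/4}S(V))$. If $V<1$, that sum has $O(1)$ terms and is $O(P^{1/3})$.
\end{proof}

\section{Estimation of the dual sum}\label{sec:dual}

\begin{proposition}\label{prop:dual}
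If $1\le V\ll P/H_0^2$, then $S(V)\ll(PV)^{1/4}P^{-\delta/2}$.
\end{proposition}
\begin{proof}
Let $S=\sum_{y\in\mathcal J}\e(f(y))$ with $\mathcal J=\{y_0+1,\dots,y_0+m\}\subset[V,5V]$, and put
\[
q=V^{3/2}P^{-1/2},\qquad\Lambda=P^\delta .
\]
The assertion is that $S\ll V(q\Lambda)^{-1/2}$. This is trivial if $q\Lambda\le2$, so we assume that $q\Lambda>2$. By
\eqref{eq:param},
\begin{equation}\label{eq:key}
q^{19}V^{-4}=V^{49/2}P^{-19/2}\ll P^{15}H_0^{-49}=\Lambda^{-49}.
\end{equation}
In particular $q\ll V^{4/19}$. Also $V=(q^2P)^{1/3}\ge P^{1/4}$, so $\Lambda\le V^{1/25}$. We record that
\begin{equation}\label{eq:room}
q^2\Lambda^3\ll V^{3/5},\qquad V^2\ll P .
\end{equation}

\emph{Step 1: Weyl differencing.} By the Weyl--van der Corput inequality \cite[Lemma~2.5]{GK},
\begin{equation}\label{eq:weyl}
|S|^2\ll\frac{V^2}{q\Lambda}+\frac V{q\Lambda}\sum_{1\le h\le q\Lambda}|S_h|,\qquad S_h=\sum_{y,\,y+h\in\mathcal J}\e(f_h(y)),
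\end{equation}
where $f_h(y)=f(y+h)-f(y)$. So it suffices to prove that $\sum_{h\le q\Lambda}|S_h|\ll V$. We consider a range $R\le h<2R$,
where $R\le q\Lambda$ is a power of two, and put
\[
N=\bigl\lceil(qV/R)^{1/2}\bigr\rceil .
\]
By \eqref{eq:room} we have $V^{1/3}\le N\ll V^{2/3}$ and
\begin{equation}\label{eq:N}
\frac RV+\frac VP\ll\frac1N,\qquad R\ll N .
\end{equation}
For $j\ge2$, \eqref{eq:f} gives $f_h^{(j)}(y)=\int_0^hg^{(j)}(y+u)\,du$. Here $g(y)=(Py)^{1/2}(1+y/4P)^{1/2}$. Using the first bound
in \eqref{eq:N}, we find for $y\asymp V$ that
\begin{equation}\label{eq:derivs}
f_h^{(j)}(y)=a_j\,hP^{1/2}y^{1/2-j}\bigl(1+O(1/N)\bigr),\qquad a_2=-\tfrac14,\quad a_3=\tfrac38,\quad a_4=-\tfrac{15}{16}.
\end{equation}
Thus $-f_h''\asymp R/q$, $f_h'''\asymp N^{-2}$ and $f_h^{(4)}\ll N^{-2}V^{-1}$.

\emph{Step 2: cubic sums.} Divide $S_h$ into blocks $\{y+1,\dots,y+N'\}$ with $N'\le N$ and $y\in y_0+N\Z$. For such a block put
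\[
c(h,y)=f_h''(y),\qquad\mu(h,y)=\tfrac12f_h'''(y)\asymp N^{-2}.
\]
On the block, the difference between $f_h$ and its cubic Taylor polynomial at $y$ has derivative $O(N/V)$. Its total variation
is therefore $\ll N^2/V\ll q/R$. By partial summation,
\begin{equation}\label{eq:blocks}
\sum_{R\le h<2R}|S_h|\ll\Bigl(1+\frac qR\Bigr)\sum_{(h,y)}S^*\bigl(c(h,y),\mu(h,y);N\bigr).
\end{equation}

\emph{Step 3: the hypotheses of Theorem~\ref{thm:sieve}.} For fixed $h$, the numbers $c(h,y)$ increase with $y$ in steps of size
$\asymp1/N$, and they lie in an interval of length $\Delta\asymp R/q$. We have $\Delta^3N^2\asymp VR^2/q^2$, which is large by
\eqref{eq:room}. So $\Delta\ge N^{-2/3}$, and hypothesis (a) holds. Note that $\Delta N\asymp V/N$.

To check (b), fix $(h,y)$, and let $(h',y')$ be a pair for which $c'=c(h',y')$ and $\mu'=\mu(h',y')$ satisfy
\[
\|c'-c(h,y)\|\le N^{-1},\qquad|\mu'-\mu(h,y)|\le N^{-3}.
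\]
Since $c'\ll R/q\le\Lambda$, the number $c'$ lies in one of $O(\Lambda)$ intervals of length $2/N$. Once the interval is chosen,
$c'$ is determined up to a factor $1+O(q/(RN))=1+O(N/V)$. Also $\mu'$ is determined up to a factor $1+O(1/N)$. By \eqref{eq:derivs},
\[
y'=-\frac{3c'}{4\mu'}\bigl(1+O(1/N)\bigr).
\]
So $y'$ lies in an interval of length $\ll N+V/N\ll N\Lambda$, which contains $O(\Lambda)$ points of $y_0+N\Z$. When $y'$ is given,
\eqref{eq:derivs} with $j=3$ determines $h'$ up to an error $O(R/N)=O(1)$. Hence (b) holds with $B\ll\Lambda^2$.

\emph{Step 4: summation.} By \eqref{eq:blocks} and Theorem~\ref{thm:sieve},
\begin{align*}
\sum_{R\le h<2R}|S_h|&\ll\Bigl(1+\frac qR\Bigr)\Lambda^{1/10}N^{13/20+\eps}\Bigl(\frac{RV}N\Bigr)^{19/20}\\
&\ll\Bigl(1+\frac qR\Bigr)\Lambda^{1/10}R^{11/10}q^{-3/20}V^{4/5+\eps}\ll\Lambda^{6/5}q^{19/20}V^{4/5+\eps},
\end{align*}
where we used $R\le q\Lambda$ in the last step. By \eqref{eq:key} this is $\ll V^{1+\eps}\Lambda^{-5/4}$. There are $O(\log P)$ values
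of $R$. Taking $\eps=\delta$, we obtain $\sum_{h\le q\Lambda}|S_h|\ll V$, and the proposition follows from \eqref{eq:weyl}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Lemma~\ref{lem:transf} and Proposition~\ref{prop:dual} give
\[
\Pc\ll P^{-\delta/2}\log P .
\]
So for all large $T$, Proposition~\ref{prop:detect} provides a sign change of $Z$ in $[T-H,T+H]$, where
\[
H=P^{15/49+2\delta}\le T^{15/98+\delta}.
\]
Given $\eps\in(0,\frac1{50}]$, we take $\delta=\eps/2$ and apply this with $T+\frac12T^{15/98+\eps}$ in place of $T$. For large $T$ the
resulting interval is contained in $[T,T+T^{15/98+\eps}]$.\qed

\section{Further remarks}\label{sec:remarks}

\begin{remark}[The gain from the family]
One may also apply Theorem~\ref{thm:sieve} to each shift $h$ separately. For $h\asymp q$ this gives $S_h\ll V^{4/5+\eps}$, and
\eqref{eq:goal} then requires $q^5\le V$, which is the barrier $2/13$ of \S\ref{subsec:barrier}. The improvement to
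$q^{19}\le V^4$ is possible because different shifts occupy different boxes in $\Xc$. This rests on the fact that
$f^{(4)}/f'''$ is strictly monotonic. It would fail for an exponential phase, for which a change of $h$ can be compensated by a
translation of $y$.
\end{remark}

\begin{remark}[The limits of the method]\label{rem:limits}
The exponent $20$ is the critical one in Fact~\ref{fact:BDG}, and the boxes of Lemma~\ref{lem:boxes} overlap only $O(\Lambda^2)$
times in our application. So neither of these two steps leaves room for a further power saving. Square root cancellation in
all the sums $S_h$ would give $\sigma=\frac12$ in \eqref{eq:theta}, that is, $\theta=\frac18$. The expected value $\theta=0$ would
follow from square root cancellation in the dual sum $S$ itself, and it remains open.
\end{remark}

\end{document}
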